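\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\newcommand{\Scal}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}

\title[Conformal Blow-Down]{Counterexamples to Schoen's Conjecture from Dimension Five via Conformal Blow-Down}
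\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C21; Secondary 53C23, 57R65}

\begin{abstract}
The cylindrical conformal blow-up of Bi--Zhu trades a singular set for a complete end. We reverse this operation on self-similar ends, and show that Schoen's conjecture on \(L^\infty\)-metrics fails in every dimension \(n\ge5\). The manifold \(K3\times\T^{n-4}\) has no smooth metric of positive scalar curvature, but it carries an \(L^\infty\)-metric which is smooth and has positive scalar curvature outside a torus of codimension four. The earlier counterexamples of Cecchini--Frenck--Zeidler have dimension and codimension at least eight. By dimension descent we prove that our singular set has the least possible dimension. We also determine which spin manifolds of dimension five or six with free abelian fundamental group carry such singular metrics.
\end{abstract}

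\maketitle

\section{Introduction}

An \emph{\(L^\infty\)-metric} on a closed manifold \(M\) is a measurable symmetric \(2\)-tensor \(g\) with \(\Lambda^{-1}g_0\le g\le\Lambda g_0\) for some smooth metric \(g_0\) and some constant \(\Lambda\). Schoen predicted that singularities of such a metric in codimension at least three cannot hide an obstruction to positive scalar curvature (psc). The following formulation is recorded by Li--Mantoulidis \cite{LM}.

\begin{conjecture}[Schoen]
Let \(M^n\) be a closed manifold which admits no smooth psc metric. Let \(g\) be an \(L^\infty\)-metric which is smooth, with \(R_g\ge0\), outside a closed submanifold \(S\) of codimension at least three. Then \(g\) is Ricci-flat and extends smoothly across \(S\).
\end{conjecture}

Li--Mantoulidis proved the conjecture for \(n=3\), and Cecchini--Frenck--Zeidler \cite{CFZ} disproved it for \(n\ge8\). This left the dimensions \(4\le n\le7\). In this paper we settle the dimensions five, six and seven.

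\begin{theoremA}
For every \(n\ge5\), the manifold \(K3\times\T^{n-4}\) carries an \(L^\infty\)-metric which is smooth and has positive scalar curvature outside \(\{p\}\times\T^{n-4}\). In particular, Schoen's conjecture is false in every dimension \(n\ge5\).
\end{theoremA}

The second assertion follows from the first, because \(K3\times\T^{n-4}\) has no smooth psc metric by Gromov--Lawson \cite{GL1}.

Most previous results support the conjecture. Kazaras \cite{Kazaras} obtained the obstruction for point singularities on enlargeable \(4\)-manifolds, and Lee--Tam \cite{LT} treated continuous metrics. More recently, Wang--Wang--Xie \cite{WWX} treated tori, Bi--Zhu \cite{BZ} treated enlargeable manifolds in all dimensions, and Khuri--Wang--Wang \cite{KWW} proved the corresponding positive mass theorem. For smooth psc metrics on spin manifolds, all higher \(\widehat A\)-genera are now known to vanish \cite{MWXYZ}. Theorem~A shows that a singular circle in a \(5\)-manifold already destroys this vanishing.

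In the counterexamples of \cite{CFZ}, the singular set has codimension at least eight. The model there is a cone over a psc metric on a sphere which does not extend to a psc metric on the ball. Such a model is not available in codimension four, since the space of psc metrics on \(S^3\) is contractible \cite{BK}. As far as we know, no counterexample with \(n<8\) has been found before, nor one whose singular set must have codimension less than eight.

Our starting point is the method of Bi--Zhu \cite{BZ}, which grew out of the conformal blow-up arguments in \cite{HSY,BHHSZ,BW}. They push a singular set \(S\) to infinity by a conformal factor of the \emph{cylindrical rate} \(\dist(\cdot,S)^{-2}\), keeping a uniform lower bound for a weighted scalar curvature. They then choose slices transverse to \(S\). We use this idea in both directions. Run forward, it yields obstructions. Run backward, it suggests looking for a complete psc end comparable to \(\dist(\cdot,S)^{-2}g_0\), and then blowing it down. Nothing requires such an end to be fibered over \(S\) by psc spheres. We use this freedom to let the geometry oscillate along \(S\), at a scale comparable to the distance from \(S\).

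The case \(n=5\) shows the mechanism. Let \(M=K3\times S^1\) and \(S=\{p\}\times S^1\). The \(K3\) surface has a handle decomposition with one \(0\)-handle, twenty-two \(2\)-handles and one \(4\)-handle \cite{HKK}. Hence \(M=W\cup X\), where \(W\) is a tube around \(S\) with twenty-two \(2\)-handles attached, and \(X\) has only handles of index at most two. The piece \(X\) carries a psc metric which is a product near its boundary
\[
   \Sigma=(S^3\times S^1)\,\#\,22\,(S^2\times S^2).
\]
The piece \(W\) embeds in \(\R^4\times S^1\), so its topology does not remember \(K3\). The obstruction is stored in the boundary metric \(\gamma\) on \(\Sigma\).

Now consider the expanding map \(\Phi(y,x)=(\ell y,\ell x)\) of \(\R^4\times S^1\). For a large integer \(\ell\), the domain \(\Phi^{-1}(W)\) lies inside \(W\). Its boundary metric \(\Phi^*\gamma\) stores the obstruction of the \(\ell\)-fold cover of \(K3\times S^1\), and this cover is again \(K3\times S^1\). The two obstructions therefore cancel on the shell \(W\setminus\Phi^{-1}(W)\), and the shell carries a psc metric with these boundary values. Its preimages under the iterates of \(\Phi\) fill \(W\setminus S\) and form the required complete end. The blow-down gives an \(L^\infty\)-metric, because \(\Phi\) is a homothety of the flat metric.

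The construction of boundary metrics from handlebodies goes back to Gromov--Lawson \cite{GL2} and Carr \cite{Carr}, and the infinite repetition is in the spirit of Mazur \cite{Mazur}. The new point is the cancellation between a manifold and its self-cover, which makes the repetition possible along a singular set of positive dimension.

The same argument applies to every simply connected spin manifold.

\begin{theoremB}
Let \(N^q\) be a closed simply connected spin manifold with \(q\ge3\), and let \(k\ge0\) satisfy \(q+k\ge5\). Set \(M=N\times\T^k\) and \(S=\{p\}\times\T^k\). Fix a smooth metric \(g_0\) on \(M\) and write \(\rho=\dist_{g_0}(\cdot,S)\). Then \(M\) carries an \(L^\infty\)-metric \(g\), smooth on \(M\setminus S\), such that
\[
   R_g\ge c\rho^{-2},
   \qquad
   |\nabla_{g_0}^j g|_{g_0}\le C_j\rho^{-j}\quad(j\ge1)
\]
for some constants \(c,C_j>0\). In particular, \(g\in W^{1,s}\) for every \(s<q\).
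\end{theoremB}

We call \(g\) a \emph{singular psc metric} with singular set \(S\) if \(g\) is an \(L^\infty\)-metric, \(S\) is a closed submanifold all of whose components have codimension at least three, and \(g\) is smooth with \(R_g>0\) on \(M\setminus S\). We allow \(S=\emptyset\). The forward use of the blow-up shows that the singular set in Theorem~A cannot be made smaller.

\begin{theoremC}
Let \(n\ge5\). The singular set of any singular psc metric on \(K3\times\T^{n-4}\) has dimension at least \(n-4\).
\end{theoremC}

The two directions together give a classification. Let \(M^n\) be a closed connected spin manifold with \(\pi_1(M)\cong\Z^r\), and let \(u=(u_1,\ldots,u_r):M\to\T^r\) be a smooth classifying map. For \(I\subset\{1,\ldots,r\}\) with \(|I|\le n\), let \(M_I\) be a regular fiber of \((u_i)_{i\in I}\). It is a closed spin manifold of dimension \(n-|I|\).

\begin{theoremD}
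Let \(M\) be as above, with \(n\in\{5,6\}\).
\begin{enumerate}
\item \(M\) carries a singular psc metric if and only if every \(M_I\) of dimension at most two is spin null-bordant. In this case the singular set can be chosen to be a disjoint union of tori of codimension four.
\item \(M\) carries a singular psc metric whose singular set has codimension at least five if and only if it carries a smooth psc metric. This happens if and only if every \(M_I\) is spin null-bordant.
\end{enumerate}
\end{theoremD}

Thus, in this class, singularities remove exactly the obstructions given by the signatures of the \(4\)-dimensional slices.

\begin{remark}
We do not decide the conjecture in dimension four. Remark~\ref{rem:four} shows that a proof in that dimension would produce a psc metric on every homotopy \(4\)-sphere arising from a smoothly embedded \(S^3\subset\R^4\).
\end{remark}

Section~\ref{sec:tools} collects the facts on weighted scalar curvature and surgery that we need. Section~\ref{sec:conformal} treats the conformal blow-up and blow-down. In Section~\ref{sec:shell} we construct the psc shell and prove Theorems~A and~B. In Section~\ref{sec:descent} we carry out the descent and prove Theorems~C and~D.

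\section{Weighted scalar curvature and surgery}
\label{sec:tools}

The torus \(\T^k=\R^k/\Z^k\) always has the spin structure of its translation-invariant framing. We write \(-X\) for a spin manifold \(X\) with the opposite spin structure. A metric is a \emph{product near the boundary} if it has the form \(\gamma+dt^2\) in a collar. Collars are unique up to isotopy, so this collar may be prescribed after pulling back by a diffeomorphism fixing the boundary pointwise.

\subsection{Weighted scalar curvature}

For a \(d\)-manifold and \(\lambda<0\), we follow \cite{BZ} and put
\[
   \Scal_f^{d,\lambda}(g)
   =R_g+2\Delta_gf-\frac{1-(d-1)\lambda}{1-d\lambda}\,|df|_g^2 .
\]
The next lemma restates \cite[Propositions~2.2 and~2.5, Remark~2.4, Lemma~2.6]{BZ} in the cases we use.

\begin{lemma}\label{lem:weighted}
Let \(n\ge3\) and \(\lambda<0\).
\begin{enumerate}
\item Set
\[
   \theta=\sqrt{\frac{(n-1)(1-(n-1)\lambda)}{1-\lambda}},
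   \qquad
   \tau=\frac{n-2}{1+\theta},
\]
and \(\beta=\frac{n-1}{n-2}(\theta-\theta^{-1})\), \(K=\frac{2(n-1)}{\tau\theta}\). For every smooth \(w>0\) on a Riemannian \(n\)-manifold,
\[
   w^{2/\tau}\,\Scal^{n,\lambda}_{\beta\log w}(w^{2/\tau}g)
   =R_g-Kw^{-1}\Delta_gw .
\]
\item If \(d\ge2\) and \(\Scal_f^{d,\lambda}(g)>0\), then \(e^{-2f/(d-1)}g\) is a psc metric.
\item Suppose \(\Scal_f^{n,\lambda}(g)\ge\sigma>0\) and \(2|dh|-h^2/(1-\lambda)\le\sigma/2\). If a closed two-sided hypersurface \(\Sigma\) is a stable critical point of
\[
   \Omega\longmapsto\int_{\partial\Omega}e^{-f}-\int_\Omega h\,e^{-f},
\]
then \(\Scal_{f'}^{n-1,\lambda}(g|_\Sigma)>0\) for some \(f'\). In particular, \(\Sigma\) admits a psc metric.
\end{enumerate}
\end{lemma}

As \(\lambda\to-\infty\), we have \(\tau\to(n-2)/n\). From now on we fix \(\lambda\le-1\), depending only on \(n\), such that \(0<\tau<1\).

\subsection{Surgery relative to the boundary}

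We use three classical theorems.
\begin{enumerate}
\item[(S1)] A psc metric can be carried through a surgery of codimension at least three, without being changed outside a given neighborhood of the surgery sphere \cite{GL2,SY}.
\item[(S2)] A compact \(n\)-manifold built from handles of index at most \(n-3\) has a psc metric which is a product near the boundary \cite{Gajer}.
\item[(S3)] Let \(V\) be a compact connected \(d\)-dimensional cobordism starting at \(X\), which is a product along \(\partial X\). If \((V,X)\) is \(j\)-connected and \(j\le d-4\), then \(V\) is obtained from \(X\times[0,1]\) by attaching handles of index greater than \(j\) \cite{Wall}.
\end{enumerate}

The following relative form of the bordism theorem is well known; compare \cite{RS}. We give the proof because we need it in dimension five.

\begin{lemma}\label{lem:bordism}
Let \(X\) and \(X'\) be compact spin manifolds of dimension \(n\ge5\) with maps to \(\T^r\). Suppose that their boundaries are identified, compatibly with the spin structures and the maps, and that
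\[
   [X\cup-X']=0\quad\text{in }\Omega_n^{\Spin}(\T^r).
\]
Suppose that \(X\) is connected and that \(\pi_1(X)\to\Z^r\) is an isomorphism. Then, for every psc metric \(g'\) on \(X'\), there is a psc metric on \(X\) which agrees with \(g'\) near the boundary.
\end{lemma}

\begin{proof}
A null-bordism of \(X\cup-X'\) can be viewed as a spin cobordism \(V^{n+1}\) over \(\T^r\) from \(X\) to \(X'\) which is a product along the boundary. Interior surgeries on \(0\)-spheres and circles make \(V\) connected and make \(\pi_1(V)\to\Z^r\) an isomorphism.

Now \(\pi_2(V,X)\) is a finitely generated \(\Z[\Z^r]\)-module and a quotient of \(\pi_2(V)\). Represent generators by disjoint embedded \(2\)-spheres in \(\Int V\). Their normal bundles are trivial because \(V\) is spin. Since \(\dim V\ge6\), surgery on these spheres makes \((V,X)\) \(2\)-connected.

By (S3), \(V\) is obtained from \(X\times[0,1]\) by attaching handles of index at least three. Reading this decomposition backward, we obtain \(X\) from \(X'\) by interior surgeries of codimension at least three. The lemma follows from (S1).
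\end{proof}

\section{Conformal changes near singular sets}
\label{sec:conformal}

\subsection{Blow-up}

Let \(M^n\) be closed, \(n\ge3\), with a smooth background metric \(g_0\). Given a closed submanifold \(S\), fix a smooth function \(\rho:M\setminus S\to(0,1]\) which equals \(\dist_{g_0}(\cdot,S)\) near \(S\). The next statement is a case of the blow-up in \cite[Section~3]{BZ}. For a submanifold the proof is short.

\begin{proposition}\label{prop:blowup}
Suppose that \(M\) carries a singular psc metric \(g\) with singular set \(S\). Then there are a smooth metric \(\widetilde g\) and a smooth function \(f\) on \(M\setminus S\), and constants \(c,\sigma>0\), such that
\begin{equation}\label{eq:blowup}
   \widetilde g\ge c\rho^{-2}g_0,
   \qquad
   \Scal_f^{n,\lambda}(\widetilde g)\ge\sigma .
\end{equation}
\end{proposition}

\begin{proof}
Put \(V=R_g/(1+R_g)\), so that \(0<V<1\) almost everywhere. Let \(v\in W^{1,2}(M)\) solve
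\[
   -\tfrac{4(n-1)}{n-2}\Delta_gv+Vv=1 .
\]
By De Giorgi--Nash--Moser theory, \(v\) is continuous and positive on \(M\). It is smooth outside \(S\). The \(L^\infty\)-metric \(v^{4/(n-2)}g\) has scalar curvature
\[
   v^{-\frac{n+2}{n-2}}\bigl(1+(R_g-V)v\bigr)\ge v^{-\frac{n+2}{n-2}} .
\]
We may therefore assume that \(R_g\ge\sigma_0>0\).

The Green function \(G\) of \(-\Delta_g+1\) on \(M\) is comparable to \(\dist_{g_0}(x,y)^{2-n}\); see \cite{LSW} or \cite[Proposition~3.7]{BZ}. Define
\[
   \Theta(x)=\int_MG(x,y)\,\rho(y)^{-2-\tau}\,d\mu_g(y),
   \qquad x\in M\setminus S .
\]
Since \(S\) has codimension at least three and \(2+\tau<3\), the integral of \(\rho^{-2-\tau}\) over any ball of radius \(s\) is at most \(Cs^{n-2-\tau}\). Hence an annulus of radius comparable to \(s\) around \(x\) contributes at most \(Cs^{-\tau}\) to \(\Theta(x)\). The ball around \(x\) whose radius is a small fixed multiple of \(\rho(x)\) contributes an amount comparable to \(\rho(x)^{-\tau}\). Summing over the remaining dyadic annuli gives
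\[
   C^{-1}\rho^{-\tau}\le\Theta\le C\rho^{-\tau}.
\]
On \(M\setminus S\) the function \(\Theta\) is smooth and satisfies \(-\Delta_g\Theta=\rho^{-2-\tau}-\Theta\). Writing \(\alpha=2/\tau\), we obtain constants \(A,B>0\) with
\[
   -\Delta_g\Theta\ge A\Theta^{1+\alpha}-B .
\]

Choose \(\varepsilon>0\) with \(K\varepsilon B\le\sigma_0/2\), and set
\[
   w=1+\varepsilon\Theta,\qquad
   \widetilde g=w^\alpha g,\qquad
   f=\beta\log w .
\]
The first inequality in \eqref{eq:blowup} follows from the lower bound for \(\Theta\). By Lemma~\ref{lem:weighted}(1),
\[
   \Scal_f^{n,\lambda}(\widetilde g)
   \ge\frac{\sigma_0}{2}\,w^{-\alpha}
   +KA\varepsilon^{-\alpha}\Bigl(\frac{\varepsilon\Theta}{w}\Bigr)^{1+\alpha}.
\]
The first term has a positive lower bound where \(\varepsilon\Theta\le1\), and the second has one where \(\varepsilon\Theta\ge1\).
\end{proof}

\subsection{Blow-down}

Let \(E=\R^q\times\T^k\), with coordinates \((y,x)\) and flat metric \(g_E\), and let \(S=\{0\}\times\T^k\). For an integer \(\ell\ge2\), define
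\[
   \Phi:E\to E,\qquad \Phi(y,x)=(\ell y,\ell x).
\]
This is a covering map, and \(\Phi^*g_E=\ell^2g_E\).

Let \(W_0\subset E\) be a compact smooth domain containing \(S\) in its interior. Set
\[
   W_j=\Phi^{-j}(W_0),\qquad
   \Sigma_j=\partial W_j,\qquad
   C_j=W_j\setminus\Int W_{j+1},
\]
and assume \(W_1\subset\Int W_0\). The shells \(C_j=\Phi^{-j}(C_0)\) then fill \(W_0\setminus S\), and \(|y|\) is comparable to \(\ell^{-j}\) on \(C_j\).

\begin{proposition}\label{prop:blowdown}
Suppose that \(C_0\) has a psc metric which is a product near the boundary, with boundary metrics \(\gamma\) on \(\Sigma_0\) and \(\Phi^*\gamma\) on \(\Sigma_1\). Then \(W_0\setminus S\) has a smooth metric \(g\) which equals \(\gamma+dt^2\) near \(\Sigma_0\) and satisfies
\begin{equation}\label{eq:blowdown}
   \Lambda^{-1}g_E\le g\le\Lambda g_E,\qquad
   R_g\ge c|y|^{-2},\qquad
   |\nabla_{g_E}^ig|_{g_E}\le\Lambda_i|y|^{-i}\quad(i\ge1)
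\end{equation}
for some positive constants \(\Lambda,c,\Lambda_i\).
\end{proposition}

\begin{proof}
Write \(n=q+k\), and note that \(R_\gamma>0\). Choose a smooth function \(\varphi\) on \([0,1]\) which equals \(0\) near \(0\) and \(-\log\ell\) near \(1\). On \(\Sigma_1\times[0,L]\), the metric \(e^{2\varphi(t/L)}(\Phi^*\gamma+dt^2)\) has scalar curvature
\[
   e^{-2\varphi}\Bigl(R_{\Phi^*\gamma}
   -\frac{2(n-1)\varphi''+(n-1)(n-2)\varphi'^2}{L^2}\Bigr).
\]
This is positive for large \(L\). Attach this cylinder to \(C_0\) along \(\Sigma_1\), and identify the result with \(C_0\).

Fix a two-sided collar of \(\Sigma_0\) in \(E\), and give \(\Sigma_1\) the collar pulled back by \(\Phi\). Using these collars, we obtain a psc metric \(G\) on \(C_0\) with
\[
   G=\gamma+dt^2\ \text{ near }\Sigma_0,
   \qquad
   G=\ell^{-2}\Phi^*(\gamma+dt^2)\ \text{ near }\Sigma_1 .
\]
Define
\[
   g=\ell^{-2j}(\Phi^j)^*G\quad\text{on }C_j .
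\]
On both sides of \(\Sigma_j\), \(j\ge1\), this metric equals \(\ell^{-2j}(\Phi^j)^*(\gamma+dt^2)\). Hence \(g\) is smooth on \(W_0\setminus S\).

The estimates \eqref{eq:blowdown} hold on \(C_0\) by compactness. We also have \(g_E=\ell^{-2j}(\Phi^j)^*g_E\), and \(\Phi^j\) multiplies \(|y|\) by \(\ell^j\). The estimates therefore hold on every \(C_j\) with the same constants.
\end{proof}

The metrics \((\Phi^j)^*G\) are uniformly comparable to \(|y|^{-2}g_E\) and have uniformly positive scalar curvature. In this sense Proposition~\ref{prop:blowdown} undoes a blow-up at the cylindrical rate.

\section{Self-similar shells}
\label{sec:shell}

Throughout this section, \(N^q\), \(k\), \(M\) and \(S\) are as in Theorem~B, and \(n=q+k\ge5\). An oriented chart \(\R^q\subset N\) centered at \(p\) identifies \(E=\R^q\times\T^k\) with an open subset of \(M\). Put \(U=D^q\times\T^k\), and write \(u\) for the projection of \(M\), or of \(E\), to \(\T^k\).

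\subsection{Splitting off the two-handles}

\begin{lemma}\label{lem:splitting}
There is a decomposition \(M=W\cup X\) along a closed hypersurface with the following properties.
\begin{enumerate}
\item \(W\) is obtained from \(U\) by attaching \(2\)-handles, and \(u\) induces an isomorphism \(\pi_1(W)\to\Z^k\).
\item \(X\) is built from handles of index at most \(n-3\).
\item There is an embedding \(\iota:W\to E\) which is the identity on \(U\) and preserves the spin structure. Moreover, \(u\circ\iota\) is homotopic to \(u|_W\).
\end{enumerate}
\end{lemma}

\begin{proof}
Since \(q\ge3\) and \(N\) is simply connected, the manifolds \(\partial U\), \(U\), \(M\setminus\Int U\) and \(M\) are connected, and \(u\) identifies all their fundamental groups with \(\Z^k\). In particular, \((M\setminus\Int U,\partial U)\) is \(1\)-connected. By (S3), which applies because \(n\ge5\), the manifold \(M\) is obtained from \(U\) by attaching handles of index at least two. Order them by index. Let \(W\) be the union of \(U\) and the \(2\)-handles, and let \(X\) be the union of the other handles.

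The dual handles of \(X\) have index at most \(n-3\), which proves (2). The map \(\pi_1(U)\to\pi_1(W)\) is onto, and its composition with \(u_*\) is an isomorphism. This proves (1).

It follows that the attaching circles of the \(2\)-handles are null-homotopic in \(U\), and hence in \(\partial U\). By general position in dimension \(n\ge5\), they bound disjoint embedded discs in \(E\setminus\Int U\), which meet \(\partial U\) transversely and only along their boundaries. A tubular neighborhood of such a disc is a \(2\)-handle attached to \(U\) along the same circle as the original handle.

It remains to compare the framings. The normal bundle of a circle in \(\partial U\) has rank \(n-2\ge3\), so it has two homotopy classes of oriented framings. The spin structure of \(U\) extends over the attached handle for exactly one of them. It extends over the original handle, which lies in the spin manifold \(M\). It also extends over the new handle, which lies in the spin manifold \(E\). The framings therefore agree, and the identity of \(U\) extends to an embedding \(\iota:W\to E\).

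Finally, \(W\) is obtained from \(U\) by attaching \(2\)-cells, up to homotopy. Hence a spin structure on \(W\), and the homotopy class of a map \(W\to\T^k\), are determined by their restrictions to \(U\). This proves (3).
\end{proof}

By (S2), \(X\) has a psc metric \(g_X\) which is a product near the boundary. Set \(W_0=\iota(W)\), and let \(\gamma\) be the boundary metric of \(g_X\), transported by \(\iota\) to \(\Sigma_0=\partial W_0\).

\subsection{The psc shell}

Choose an integer \(\ell\ge2\) so large that \(|y|<\ell\) on \(W_0\). We use the notation \(\Phi,W_j,\Sigma_j,C_j\) from Section~\ref{sec:conformal}. Then
\[
   W_1\subset\Int U\subset\Int W_0 .
\]

\begin{proposition}\label{prop:shell}
The shell \(C_0\) has a psc metric which is a product near the boundary, with boundary metrics \(\gamma\) on \(\Sigma_0\) and \(\Phi^*\gamma\) on \(\Sigma_1\).
\end{proposition}

\begin{proof}
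We verify the hypotheses of Lemma~\ref{lem:bordism}.

\medskip
\noindent{\bf Step 1: The self-cover.}
Define \(\varpi:M\to M\) by \(\varpi(z,x)=(z,\ell x)\), and set
\[
   \widetilde W=\varpi^{-1}(W),\qquad
   \widetilde X=\varpi^{-1}(X).
\]
The coverings \(\widetilde W\to W\) and \(W_1\to W_0\) both correspond to the subgroup \(\ell\Z^k\subset\Z^k\). Hence \(\iota\) lifts to a diffeomorphism
\[
   \widetilde\iota:\widetilde W\to W_1,
   \qquad
   \Phi\circ\widetilde\iota=\iota\circ\varpi,
\]
given on \(U\) by \((y,x)\mapsto(y/\ell,x)\).

Multiplication by \(\ell\) preserves the translation-invariant framing up to scale. Thus \(\varpi\) and \(\Phi\) preserve the spin structures, and so does \(\widetilde\iota\). The maps \(u\circ\widetilde\iota\) and \(u|_{\widetilde W}\) agree on \(U\), and are therefore homotopic.

Gluing by \(\iota\) and \(\widetilde\iota\), we obtain two descriptions of the same spin manifold over \(\T^k\):
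\begin{equation}\label{eq:two}
   M\cong X\cup_{\Sigma_0}W_0,
   \qquad
   M\cong\widetilde X\cup_{\Sigma_1}W_1 .
\end{equation}
After homotopies, the maps to \(\T^k\) restrict on \(W_0\) and \(W_1\) to the projection of \(E\).

\medskip
\noindent{\bf Step 2: The bordism class.}
Put \(X'=(-X)\sqcup\widetilde X\). Its boundary is identified with \(\partial C_0\). The metrics \(g_X\) and \(\varpi^*g_X\) define a psc metric on \(X'\) which is a product near the boundary, with boundary metrics \(\gamma\) and \(\Phi^*\gamma\). Cutting and pasting along \(\Sigma_1\), and using \eqref{eq:two}, we find in \(\Omega_n^{\Spin}(\T^k)\) that
\[
\begin{aligned}
   [C_0\cup-X']
   &=[X\cup C_0\cup-\widetilde X]\\
   &=[X\cup C_0\cup W_1]-[\widetilde X\cup W_1]
    =[M]-[M]=0 .
\end{aligned}
\]

\medskip
\noindent{\bf Step 3: The fundamental group.}
The manifold \(W_1\) is obtained from a copy of \(D^q\times\T^k\) by attaching \(2\)-handles. It is thus built from handles of index at most \(\max\{k,2\}\le n-3\). Dually, \(W_0\) is obtained from \(C_0\) by attaching handles of index at least three. Hence \(C_0\) is connected, and \(\pi_1(C_0)\to\pi_1(W_0)\cong\Z^k\) is an isomorphism.

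\medskip
Lemma~\ref{lem:bordism}, applied to \(C_0\) and \(X'\), now gives the required metric.
\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem~B]
Propositions~\ref{prop:shell} and~\ref{prop:blowdown} give a metric on \(W_0\setminus S\) which satisfies \eqref{eq:blowdown} and equals \(\gamma+dt^2\) near \(\Sigma_0\). Pull it back to \(W\setminus S\) by \(\iota\), and glue it to \(g_X\) along the product collars. This gives a smooth psc metric \(g\) on \(M\setminus S\).

Since \(\iota\) is the identity on \(U\), the estimates \eqref{eq:blowdown} hold near \(S\) in the original smooth coordinates of \(M\). Together with compactness away from \(S\), they show that \(g\) is an \(L^\infty\)-metric with the asserted bounds. Finally, \(g\) is bounded and \(\rho^{-1}\in L^s\) for \(s<q\), so \(g\in W^{1,s}\).
\end{proof}

\begin{proof}[Proof of Theorem~A]
Apply Theorem~B with \(N=K3\) and \(k=n-4\).
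\end{proof}

\begin{remark}\label{rem:four}
Let \(W_0\subset\R^4\) be a compact domain bounded by a smooth \(3\)-sphere, with \(0\in\Int W_0\). Consider the homotopy spheres
\[
   Z=W_0\cup D^4,\qquad Z'=(S^4\setminus\Int W_0)\cup D^4,
\]
so that \(Z\#Z'\cong S^4\). Take \(k=0\) and \(\ell\) large. Cutting \(C_0\) along a round sphere shows that it is \(Z\#Z'\) with two balls removed, so \(C_0\cong S^3\times[0,1]\). By Cerf's theorem \cite{Cerf}, any two round metrics on \(S^3\) are joined by a path of round metrics. Hence Proposition~\ref{prop:blowdown} applies with \(\gamma\) round, and \(Z\) carries a singular psc metric with one singular point. Schoen's conjecture in dimension four would therefore imply that \(Z\) has a smooth psc metric. We do not know whether this holds for every such \(Z\).
\end{remark}

\section{Descent past the singular set}
\label{sec:descent}

\subsection{Transversality}

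Let \(M^n\) be closed, with a singular psc metric and singular set \(S\). Let \(F:M\to\T^k\) be smooth, where
\[
   k\ge1,\qquad k>\dim S .
\]
Let \(\widehat M\to M\) be the pullback of the covering \(\R^k\to\T^k\), let \(\widehat S\) be the preimage of \(S\), and let \(\widehat F:\widehat M\to\R^k\) be the lift of \(F\). This lift is proper. We lift \(\rho\) and the pair \((\widetilde g,f)\) of Proposition~\ref{prop:blowup} to \(\widehat M\setminus\widehat S\).

The set \(\widehat F(\widehat S)\) is closed and has measure zero. Fix a regular value \(z\) of \(\widehat F\) outside it. For \(0<\delta<1\), define
\[
   \Psi_\delta=\delta\rho^{-\delta}(\widehat F-z):
   \widehat M\setminus\widehat S\longrightarrow\R^k .
\]
Then \(0\) is a regular value of \(\Psi_\delta\), and \(\Psi_\delta^{-1}(0)\) is a copy of a regular fiber of \(F\), with the same normal framing up to scale.

\begin{lemma}\label{lem:transverse}
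The set \(\{|\Psi_\delta|\le1\}\) is a compact subset of \(\widehat M\setminus\widehat S\). On this set, \(|d\Psi_\delta|_{\widetilde g}\le C\delta\), with \(C\) independent of \(\delta\).
\end{lemma}

\begin{proof}
On this set we have
\[
   |\widehat F-z|\le\delta^{-1}\rho^\delta\le\delta^{-1}.
\]
Since \(\widehat F\) is proper, the set is relatively compact in \(\widehat M\). Near \(\widehat S\), the function \(|\widehat F-z|\) has a positive lower bound. The same inequality then keeps \(\rho\) away from zero, and compactness follows.

By \eqref{eq:blowup}, \(|d\widehat F|_{\widetilde g}\le C\rho\) and \(|d\log\rho|_{\widetilde g}\le C\). The derivative estimate now follows from
\[
   d\Psi_\delta=\delta\rho^{-\delta}\,d\widehat F-\delta\,\Psi_\delta\,d\log\rho .
   \qedhere
\]
\end{proof}

Thus the fiber of \(F\) lies in the middle of arbitrarily wide compact regions on which \(\Scal_f^{n,\lambda}(\widetilde g)\ge\sigma\), and these regions miss the singular set.

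\subsection{Bordism classes of fibers}

Recall that the groups \(\Omega_d^{\Spin}\) for \(d=0,\ldots,6\) are
\[
   \Z,\quad\Z/2,\quad\Z/2,\quad0,\quad\Z,\quad0,\quad0,
\]
and that \(\Omega_4^{\Spin}\) is generated by \(K3\). A closed spin psc manifold of dimension \(2\le d\le6\) is therefore null-bordant. For \(d=2\) it is a union of spheres, and for \(d=4\) we use the Lichnerowicz theorem.

\begin{proposition}\label{prop:fibers}
In the setting above, suppose that \(M\) is spin and \(3\le n\le7\). Then the regular fibers of \(F\) are spin null-bordant.
\end{proposition}

\begin{proof}
As in Gromov's torical band argument \cite{Gromov}, embed \(\T^{k-1}\times[-1,1]\) in the open unit ball of \(\R^k\), with coordinates \((\vartheta,s)\). After shrinking the interval slightly, we may assume that its boundary is transverse to \(\Psi_\delta\). Let \(P\) be its preimage under \(\Psi_\delta\), and regard \(\vartheta\) and \(s\) as maps on \(P\). By Lemma~\ref{lem:transverse}, \(P\) is a compact band and \(|ds|_{\widetilde g}\le C_1\delta\), with \(C_1\) independent of \(\delta\).

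The map \(\Psi_\delta\) is proper over the unit ball. Hence the fiber of \(F\) is spin bordant, up to sign, to a regular fiber of \(\vartheta\) on \(\{s=-1\}\). Components of \(P\) which do not meet both ends of the band contribute null-bordant parts to this fiber, and we discard them.

Set
\[
   h=-(1-\lambda)\pi C_1\delta\,\tan\frac{\pi s}{2}.
\]
For small \(\delta\),
\[
   2|dh|_{\widetilde g}-\frac{h^2}{1-\lambda}
   \le(1-\lambda)\pi^2C_1^2\delta^2\le\frac\sigma2 .
\]
Since \(n\le7\), the weighted \(\mu\)-bubble functional with this function \(h\) has a smooth minimizer \(\Omega\subset P\); see \cite[Section~3]{CL}. It contains a neighborhood of \(\{s=-1\}\) and avoids a neighborhood of \(\{s=1\}\). By Lemma~\ref{lem:weighted}(3), the closed hypersurface \(\Sigma=\partial\Omega\setminus\{s=-1\}\) admits a psc metric. A regular fiber of \(\vartheta|_\Omega\) is a spin bordism from a fiber of \(\vartheta|_{\{s=-1\}}\) to a fiber of \(\vartheta|_\Sigma\).

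It remains to prove the following statement. If \(\Sigma\) is a closed spin psc manifold of dimension \(2\le d\le6\), then the regular fibers of any smooth map \(\vartheta:\Sigma\to\T^j\) are spin null-bordant. This is the classical Schoen--Yau descent \cite{SY}, and we argue by induction on \(j\).

The case \(j=0\) was noted above. If \(j\ge1\) and \(d=2\), then \(\vartheta\) is null-homotopic. If \(j\ge1\) and \(d\ge3\), minimize area in the integral homology class dual to the first component \(\vartheta_1\). The minimizer is smooth and two-sided, and it admits a psc metric. After multiple components are replaced by parallel copies, it is a regular level set of a map homotopic to \(\vartheta_1\). Apply the induction hypothesis to this hypersurface and the other components of \(\vartheta\).
\end{proof}

\subsection{Proof of Theorem C}

For \(n\ge8\), the \(\mu\)-bubbles may develop singularities of their own. Here we use the singular descent of Bi--Zhu in the following form.

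\begin{theorem}[{\cite[Proposition~4.7 and Corollary~4.10]{BZ}}]\label{thm:BZ}
Let \(Y^r\) be closed, connected and oriented, with \(1\le r\le6\). Let \((Z^{r+k},g)\) be compact, connected and oriented, with a smooth map of nonzero degree
\[
   (Z,\partial Z)\to\bigl(Y\times[-1,1]^k,\;Y\times\partial[-1,1]^k\bigr).
\]
Let \(d_i\) be the distance between the preimages of the \(i\)-th pair of opposite faces. Suppose that \(\lambda\le-1\) and
\[
   \Scal_f^{r+k,\lambda}(g)\ge\sigma>4\pi^2(1-\lambda)\sum_{i=1}^kd_i^{-2}.
\]
Then there is a closed oriented submanifold \(X_r\subset Z\) of dimension \(r\), which maps to \(Y\) with nonzero degree and carries a metric \(g_r\) and a function \(f_r\) with \(\Scal_{f_r}^{r,\lambda}(g_r)>0\).
\end{theorem}

In the construction of \cite{BZ}, \(X_r\) is the last term of a chain of smooth submanifolds, each of which is a two-sided hypersurface in the preceding one. In particular, its normal bundle in \(Z\) is trivial.

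\begin{proof}[Proof of Theorem~C]
Put \(k=n-4\), let \(F:K3\times\T^k\to\T^k\) be the projection, and suppose that \(\dim S<k\). If \(n\le7\), Proposition~\ref{prop:fibers} says that \(K3\) is spin null-bordant, which is false.

For general \(n\), we have \(\widehat M=K3\times\R^k\) and \(\Psi_\delta^{-1}(0)=K3\times\{z\}\). Choose a regular value \(t\in(\frac12,1)\) of \(|\Psi_\delta|\). Let \(Z\) be the component of \(\{|\Psi_\delta|\le t\}\) containing \(K3\times\{z\}\). Put \(b=1/(2\sqrt k)\), and choose a smooth odd nondecreasing function \(\chi:\R\to[-1,1]\) with \(\chi'(0)>0\) and \(\chi^{-1}(1)=[b,\infty)\).

The projection to \(K3\), together with \(\chi\) applied to the components of \(\Psi_\delta\), defines a map
\[
   (Z,\partial Z)\to\bigl(K3\times[-1,1]^k,\;K3\times\partial[-1,1]^k\bigr).
\]
It has degree \(\pm1\), as one sees over \(K3\times\{0\}\). By Lemma~\ref{lem:transverse}, the distances between opposite faces are at least \(2b/(C\delta)\).

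For small \(\delta\), Theorem~\ref{thm:BZ} and Lemma~\ref{lem:weighted}(2) give a closed psc \(4\)-manifold \(X_4\subset K3\times\R^k\). Its normal bundle is trivial, and its projection to \(K3\) has nonzero degree. Thus \(TX_4\) is stably isomorphic to the pullback of \(TK3\). It follows that \(X_4\) is spin and \(\widehat A(X_4)\ne0\), which contradicts the Lichnerowicz theorem.
\end{proof}

\subsection{Proof of Theorem D}

Iterating the splitting
\[
   \Omega_n^{\Spin}(B\times S^1)\cong\Omega_n^{\Spin}(B)\oplus\Omega_{n-1}^{\Spin}(B)
\]
shows that taking slices is an isomorphism
\begin{equation}\label{eq:slices}
   \Omega_n^{\Spin}(\T^r)\longrightarrow\bigoplus_{|I|\le n}\Omega_{n-|I|}^{\Spin},
   \qquad
   [M,u]\longmapsto([M_I])_I .
\end{equation}

\begin{proof}[Proof of Theorem~D]
We begin with (2). Suppose that the singular set has codimension at least five. If \(\dim M_I\le4\), then \(|I|\ge n-4>\dim S\), and \(M_I\) is null-bordant by Proposition~\ref{prop:fibers}. Slices of dimension five or six are always null-bordant. Next, if all slices are null-bordant, then \([M,u]=0\) by \eqref{eq:slices}. Lemma~\ref{lem:bordism}, with \(X=M\) and \(X'=S^n\), then gives a smooth psc metric. Finally, a smooth psc metric is a singular one with \(S=\emptyset\). This proves (2).

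For (1), suppose first that \(M\) carries a singular psc metric. If \(\dim M_I\le2\), then \(|I|\ge n-2>\dim S\), and Proposition~\ref{prop:fibers} shows that \(M_I\) is null-bordant.

Conversely, suppose that all slices of dimension at most two are null-bordant. Then only the \(4\)-dimensional slices can be nonzero in \eqref{eq:slices}. If they all vanish, we are done by (2). Otherwise, let \(\mathcal I\) be the collection of sets \(I\) with \(|I|=n-4\) and \([M_I]\ne0\), and let \(\T^I\subset\T^r\) be the corresponding coordinate torus.

For \(I\in\mathcal I\), choose a connected sum \(N_I\) of copies of \(\pm K3\) such that the \(I\)-slice of \(N_I\times\T^I\to\T^r\) is bordant to \(M_I\). The other slices of \(N_I\times\T^I\) are empty or have dimension five or six. By \eqref{eq:slices},
\begin{equation}\label{eq:sum}
   [M,u]=\sum_{I\in\mathcal I}[N_I\times\T^I].
\end{equation}

The map \(u\) is \(2\)-connected and \(\dim\T^I\le2\). Hence each inclusion \(\T^I\to\T^r\) lifts to \(M\) up to homotopy. Since \(2(n-4)<n\), the lifts can be chosen to be disjoint embeddings. Their normal bundles are spin bundles of rank four over complexes of dimension at most two, and so they are trivial. Changing the framings if necessary, we obtain disjoint embeddings
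\[
   \R^4\times\T^I\longrightarrow M,\qquad I\in\mathcal I,
\]
which preserve the spin structures. After a homotopy, \(u\) is the standard projection on each \(D^4\times\T^I\).

Set
\[
   X=M\setminus\bigsqcup_{I\in\mathcal I}\Int(D^4\times\T^I),
   \qquad
   X'=\bigsqcup_{I\in\mathcal I}(N_I\setminus\Int D^4)\times\T^I .
\]
Then \(X\) is connected, \(\pi_1(X)\cong\Z^r\), and \([X\cup-X']=0\) by \eqref{eq:sum}. Theorem~B gives a singular psc metric on each \(N_I\times\T^I\), with singular set \(\{0\}\times\T^I\). These metrics restrict to a smooth psc metric on \(X'\). By Lemma~\ref{lem:bordism}, there is a psc metric on \(X\) which agrees with them near the boundary. Gluing back the singular metrics on the pieces \(D^4\times\T^I\) produces a singular psc metric on \(M\), whose singular set is the union of the tori \(\{0\}\times\T^I\).
\end{proof}

\end{document}
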